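\documentclass[11pt,a4paper]{amsart}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{rmk}[defi]{Remark}
\newtheorem{question}[defi]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Om}{\Omega}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Euler characteristic in Hilbert geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed strictly convex real projective manifold $M$ of dimension $2m$ satisfies the strict Hopf inequality $(-1)^m\chi(M)>0$. More precisely, $(-1)^m\chi(M)$ is comparable to the Hilbert volume of $M$, with constants depending only on the dimension and on the hyperbolicity constant.\\
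Both results come from a theorem that involves no group: every strictly convex set with $\CC^1$ boundary and of even dimension carries a nonzero square-integrable harmonic form of middle degree, with values in a natural flat bundle. The form is produced from two linked spheres in the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the topology that a Hilbert geometry imposes on its compact quotients. We show that strict convexity forces the Euler characteristic to be nonzero in every even dimension, with the sign it has for hyperbolic manifolds.

\subsection{Context}

Let $\Om$ be a properly convex open subset of $\R\PP^n$, with its Hilbert distance $d_\Om$. A \emph{closed convex projective manifold} is a compact quotient $M=\Om/\Gamma$ by a torsion-free discrete group of projective transformations. The set $\Om$ is then called \emph{divisible}. Benoist \cite{Ben04} proved that, for such a set, strict convexity, $\CC^1$ regularity of $\partial\Om$ and Gromov hyperbolicity of $d_\Om$ are equivalent. When they hold, $M$ is called \emph{strictly convex}. Hyperbolic manifolds are the first examples. In every dimension $n\ge4$ there are others which do not have the homotopy type of a hyperbolic manifold \cite{Ben06,Kap07}.\\

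A guiding problem of the subject is to find how much of hyperbolic geometry survives in this generality. For the geodesic flow, this was studied by Crampon \cite{Cra14}. Whenever $\Om$ is strictly convex with $\CC^1$ boundary, the flow contracts a stable distribution and expands an unstable one. He showed that the Lyapunov exponents are determined by the shape of $\partial\Om$. The unstable ones may lie anywhere in $[0,2]$, whereas they all equal $1$ in hyperbolic space. So these geometries behave like negatively curved spaces, with no pinching.\\

On the topological side, the basic test for such an analogy is Hopf's conjecture: a closed negatively curved Riemannian manifold of dimension $2m$ should satisfy $(-1)^m\chi>0$. The classical cases are the following:
\begin{itemize}
\item \cite{Che55} manifolds of dimension at most $4$;
\item \cite{DX84,JX00} manifolds with sufficiently pinched curvature;
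\item \cite{Gro91} K\"ahler manifolds.
\end{itemize}
None of these results applies to a general strictly convex projective manifold. The Euler characteristic of convex projective manifolds has however been considered in several recent works:
\begin{itemize}
\item \cite{Tam26} A closed convex projective $4$-manifold satisfies $\chi\ge0$. This work of Tamburelli, which brings in cohomology with flat coefficients, is the closest to ours.
\item \cite{RSS26} Every positive even integer is the Euler characteristic of a closed convex projective $4$-manifold.
\item \cite{BFR26} In each dimension, $|\chi|$ is at most a constant times the simplicial volume.
\end{itemize}

\subsection{What is proved here}

The main result is the analogue of Hopf's conjecture, in its strict form and in all dimensions.

\begin{thm}\label{hopf}
Let $M$ be a closed strictly convex projective manifold of dimension $2m$. Then
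$$(-1)^m\chi(M)>0.$$
\end{thm}

In particular, every vector field on $M$ has a zero, and no finite cover of $M$ fibres over the circle. The theorem has a quantitative form, which replaces the Gauss--Bonnet formula of hyperbolic geometry. We denote by $\Vol$ the Busemann volume of the Hilbert metric.

\begin{thm}\label{volume}
For every even $n=2m$ and every $\delta>0$, there are positive constants $c(n,\delta)$ and $c'(n)$ with the following property. If $M=\Om/\Gamma$ is a closed convex projective $n$-manifold and $(\Om,d_\Om)$ is $\delta$-hyperbolic, then
$$c(n,\delta)\,\Vol(M)\le(-1)^m\chi(M)\le c'(n)\,\Vol(M).$$
\end{thm}

The point is the lower bound. Both theorems follow from a statement about a single convex set, in the generality of \cite{Cra14}. The metrics it refers to are the projectively invariant ones of Vinberg, recalled in section \ref{secvinberg}.

\begin{thm}\label{harmonic}
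Let $\Om\subset\PP(V)$ be a strictly convex set with $\CC^1$ boundary, of dimension $2m$. There exists a nonzero square-integrable harmonic $m$-form on $\Om$ with values in $\Lambda^mV^*$.
\end{thm}

No assumption is made on Lyapunov exponents, and $d_\Om$ need not be Gromov hyperbolic. Some assumption on $\partial\Om$ is needed, since the conclusion fails for a simplex.\\

We borrow two ideas. The first is that convex cones inherit vanishing theorems of Kodaira--Nakano type from their tube domains. This goes back to Koszul and Shima (see \cite{Shi07}), and $L^2$ versions were proved by Akagawa \cite{Aka17}. A variant of it shows that harmonic forms with values in $\Lambda^mV^*$ can only occur in degree $m$. This gives $(-1)^m\chi\ge0$, but says nothing about equality.

The second comes from polytopes. Adiprasito, Nevo and Samper \cite{ANS16} proved Kalai's conjecture that the $g$-numbers of simplicial polytopes tend to infinity when the polytopes converge to a convex body with $\CC^1$ boundary. They bound these numbers from below by the homology of subsets of the boundary. Theorem \ref{harmonic} can be seen as a continuous counterpart of their result. We take from them the principle that spheres in $\partial\Om$ should produce cohomology classes, though none of their results is used.

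\subsection{Contents}

Section \ref{secvinberg} recalls the objects attached to a convex cone. In section \ref{secweights}, we solve the equation $d\beta=\alpha$ in weighted $L^2$ spaces, and show that a closed form which is square-integrable for one weight can be approximated by closed forms which are square-integrable for another.

Section \ref{seccycles} contains the main construction. We start from an $m$-dimensional disc in $\Om$ and complete it into a cycle with coefficients in $\Lambda^mV$, by pushing its boundary to infinity inside linear slices of $\Om$. What we add stays near an $(m-1)$-sphere of $\partial\Om$, and its growth is controlled.

In section \ref{seclink}, we make this construction once in $\Om$ and once in its dual, so that the two spheres are linked. The two cycles then have nonzero intersection. Approximating them by square-integrable forms proves theorem \ref{harmonic}.

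Section \ref{secdivisible} treats divisible convex sets and proves theorem \ref{hopf}. The last section is about volume and proves theorem \ref{volume}.

\vspace{.5cm}
\begin{center}
\emph{In sections \ref{secvinberg} to \ref{seccycles}, the set $\Om$ is an arbitrary properly convex open set. Strict convexity and $\CC^1$ regularity first appear in section \ref{seclink}.}
\end{center}
\vspace{.5cm}

\section{Vinberg's formalism and consequences}\label{secvinberg}

We write $a\lesssim b$ when $a\le Kb$ for some constant $K$, and $a\asymp b$ when $a\lesssim b\lesssim a$.

\subsection{The characteristic function}

Let $V$ be a real vector space of dimension $N=n+1\ge2$, with a volume form. Let $C\subset V$ be one of the two open convex cones over $\Om\subset\PP(V)$. The dual cone $C^*$ consists of the linear forms that are positive on $\overline C\smallsetminus\{0\}$, and $\Om^*$ is its projectivization. For $x\in C$, set
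$$\phi(x)=\int_{C^*}e^{-\ell(x)}\,d\ell,\qquad x^*=-d_x\log\phi,\qquad g_x=D^2_x\log\phi.$$
By Vinberg \cite{Vin63}, $g$ is a Riemannian metric on $C$, and $x\mapsto x^*$ is a diffeomorphism from $C$ onto $C^*$, with differential $-g_x$. Since $\phi$ is homogeneous of degree $-N$,
\begin{equation}\label{euler}
g_x(x,\cdot)=x^*,\qquad x^*(x)=N,\qquad |d\log\phi|_g^2=N.
\end{equation}
We denote by $|\cdot|_x$ the norms that $g_x$ induces on $V$, on $V^*$ and on their exterior powers. The cone also defines a more elementary norm on $V$:
$$\|u\|_x=\inf\{t>0,\ tx+u\in\overline C\text{ and }tx-u\in\overline C\}.$$

\begin{lemma}\label{uniform}
The following hold, with constants that do not depend on $C$ or on $x\in C$.
\begin{enumerate}
\item $|u|_x\asymp\|u\|_x$ and $\det g_x\asymp\phi(x)^2$. For each $k\ge1$, the tensor $D^k\log\phi$ is bounded with respect to $g$.
\item If $\phi^*$ is the characteristic function of $C^*$, then $\phi(x)\phi^*(x^*)\asymp1$. The norm that $C^*$ defines on $V^*$ at $x^*$ is comparable to $|\cdot|_x$.
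\item $|\ell|_x\asymp\ell(x)$ for $\ell\in\overline{C^*}$, and $|u|_x\asymp x^*(u)$ for $u\in\overline C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Benz\'ecri's theorem \cite{Ben60}, $GL(V)$ acts cocompactly on the space of pairs $(C,x)$. The ratios and norms in (1) and (2) are invariant under $GL(V)$ and depend continuously on $(C,x)$. This gives the first two points.

If $\ell\in\overline{C^*}$ and $\|u\|_x\le1$, then $|\ell(u)|\le\ell(x)$, with equality for $u=x$. This is the first half of (3). The second half is the same statement for $(C^*,x^*)$, by (2).
\end{proof}

Let $\hat x$ be the point of the ray $\R_{>0}x$ where $\phi=1$. The hypersurface $\{\phi=1\}$ is orthogonal to the rays and is identified with $\Om$. So $g$ induces a projectively invariant Riemannian metric $h$ on $\Om$, whose volume we denote by $\vol$.

The quotient of $\|\cdot\|_x$ by the line $\R x$ is the Finsler norm of the Hilbert metric. Hence $h$ is bi-Lipschitz equivalent to $d_\Om$ and $\vol\asymp\Vol$, with constants depending only on $n$. The metric $h$ is therefore complete. So is $g$, which is the product of $h$ and a line.

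We write $B(x,R)$ for Hilbert balls. By Benz\'ecri's theorem again, their volumes lie between two positive constants depending only on $n$ and $R$.

\subsection{Affine charts and duality}

Choose $x_0\in C$ and $\ell_0\in C^*$ with $\ell_0(x_0)=1$. From now on we see $\Om$ and $\Om^*$ as the bounded convex sets
$$\Om=\{x\in C,\ \ell_0(x)=1\},\qquad \Om^*=\{\ell\in C^*,\ \ell(x_0)=1\}.$$
If $x,y\in\Om$ and $d_\Om(x,y)\le R$, then $e^{-2R}x\le y\le e^{2R}x$ for the order defined by $\overline C$. So the values of $\phi$, the values of any $\ell\in\overline{C^*}$, and the norms at $x$ and $y$ are comparable, with constants depending only on $n$ and $R$. Also, the Euclidean diameter of $B(x,R)$ tends to $0$ with $R$, uniformly in $x$.

For $x\in\Om$, define
$$x^\star=\frac{x^*}{x^*(x_0)}\in\Om^*,\qquad \lambda(x)=\log\ell_0(\hat x)=\frac1N\log\phi(x),\qquad \lambda^*(x)=\log\hat x^*(x_0),$$
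where $\hat x^*=(\hat x)^*$. Thus $\hat x=e^{\lambda(x)}x$. By lemma \ref{uniform}, the map $x\mapsto x^\star$ is a bi-Lipschitz diffeomorphism from $\Om$ onto $\Om^*$. Under this map, $\lambda^*$ is the function $\lambda$ of $\Om^*$, up to a bounded error. Both functions are Lipschitz and bounded from below, and (\ref{euler}) gives
\begin{equation}\label{pairing}
x^\star(\hat x)=Ne^{-\lambda^*(x)},\qquad \hat x^*(x)=Ne^{-\lambda(x)}.
\end{equation}

Let $v(x)$ be the Euclidean volume of the symmetric convex body $\{u\in\ker\ell_0,\ x\pm u\in\overline\Om\}$. This body is the section by $\ker\ell_0$ of the unit ball of $\|\cdot\|_x$, on which the maximum of $\ell_0$ is $1$. Their volumes are thus comparable, and lemma \ref{uniform} yields
\begin{equation}\label{macbeath}
v\asymp\phi^{-1}=e^{-N\lambda}.
\end{equation}
For each fixed $R>0$, the Euclidean volume of $B(x,R)$ is comparable to $v(x)$.

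\subsection{Norms on forms}

Let $\alpha$ be a differential form on $\Om$ with values in $\Lambda^qV^*$ or $\Lambda^qV$. Its pointwise norm $|\alpha|$ is computed with $h$ on the form part and with $|\cdot|_{\hat x}$ on the values. It is invariant under the linear maps of determinant $\pm1$ that preserve $C$.

A \emph{weight} is a positive smooth function $w$ on $\Om$. We also see it as a function on $C$ which is constant on rays. The space $L^2(w)$ is defined by the norm
$$\|\alpha\|_w^2=\int_\Om|\alpha|^2\,w\,d\vol.$$
When $w=1$ we just write $L^2$ and $\|\alpha\|$. Differentials are taken in the sense of distributions.

\begin{rmk}\label{identifications}
We will use two identifications. By lemma \ref{uniform}, each changes norms by a factor bounded in terms of $n$.
\begin{itemize}
\item The volume form of $V$ identifies $\Lambda^qV$ with $\Lambda^{N-q}V^*$.
\item The map $x\mapsto x^\star$ identifies forms on $\Om$ with forms on $\Om^*$. So every statement about forms with values in $\Lambda^qV^*$ has a dual version, for forms with values in $\Lambda^qV$, in which $\lambda$ and $\lambda^*$ are exchanged.
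\end{itemize}
\end{rmk}

\section{Weighted cohomology}\label{secweights}

In this section, forms take their values in $\Lambda^qV^*$. We say that \emph{$d$ is solvable in degree $p$ in $L^2(w)$, with constant $K$}, if every closed $p$-form $\alpha\in L^2(w)$ can be written $\alpha=d\beta$ with $\|\beta\|_w\le K\|\alpha\|_w$.

\subsection{An estimate on the cone}

The only complex geometry we need is the Akizuki--Nakano inequality (see \cite[Chapter VII]{Dem}). Let $X$ be a K\"ahler manifold of complex dimension $N$, with a Hermitian line bundle whose curvature form is the K\"ahler form. Then every compactly supported smooth form $u$ of type $(q,k)$ with values in this bundle satisfies
\begin{equation}\label{nakano}
(k+q-N)\|u\|^2\le\|\bar\partial u\|^2+\|\bar\partial^*u\|^2.
\end{equation}

\begin{lemma}\label{cone}
Let $\varphi$ and $\psi$ be smooth functions on $C$. Assume that $G=D^2\varphi$ is a complete Riemannian metric and that $|d\psi|_G\le1$. For forms on $C$ with values in $\Lambda^qV^*$, set
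$$\|u\|^2=\int_C|u|_G^2\,e^{\psi-\varphi}\det G\ dx.$$
If $k+q>N$, then every closed $k$-form $f$ of finite norm can be written $f=d\gamma$ with $\|\gamma\|\le2\|f\|$.
\end{lemma}

\begin{proof}
Identify $V$ with $\R^N$. Let $X$ be the quotient of the tube $\{z\in\mathbb C^N,\ z+\bar z\in C\}$ by $i\mathbb Z^N$. Endow it with the K\"ahler form $i\partial\bar\partial\,\varphi(z+\bar z)$, and with the trivial line bundle with metric $e^{-\varphi}$. To a form $\sum u_{IJ}(x)\,dx_I\otimes e_J^*$ on $C$, we associate the form $\sum u_{IJ}(z+\bar z)\,d\bar z_I\wedge dz_J$ on $X$.

This turns $d$ into $\bar\partial$. When $\psi=0$ it preserves norms, up to a constant factor. It then also turns $d^*$ into $\bar\partial^*$, because $\bar\partial^*$ commutes with imaginary translations. So (\ref{nakano}) gives $\|u\|^2\le\|du\|^2+\|d^*u\|^2$ for compactly supported $k$-forms, when $\psi=0$.

For a general $\psi$, apply this inequality to $e^{\psi/2}u$. In terms of the norm of the statement and of the corresponding adjoint, it becomes
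$$\|u\|^2\le\|du+\tfrac12d\psi\wedge u\|^2+\|d^*u+\tfrac12\iota_{\nabla\psi}u\|^2.$$
Since $|d\psi\wedge u|^2+|\iota_{\nabla\psi}u|^2=|d\psi|^2|u|^2\le|u|^2$, we get
$$\|u\|\le2\left(\|du\|^2+\|d^*u\|^2\right)^{1/2}.$$
As $G$ is complete, this extends to all $u$ in the domains of $d$ and $d^*$.

Let now $f$ be closed. For $u$ in the domain of $d^*$, let $u_1$ be the orthogonal projection of $u$ on $\ker d$. Then $d^*u_1=d^*u$, so $|\langle f,u\rangle|=|\langle f,u_1\rangle|\le2\|f\|\,\|d^*u\|$. The Riesz representation theorem provides $\gamma$.
\end{proof}

\subsection{Back to the convex set}

We pass from $C$ to $\Om$ by integrating along rays, which lowers the degree by one.

\begin{lemma}\label{transfer}
Let $w$ be a weight, and $\vartheta$ a positive continuous function on $(0,+\infty)$ such that $\int_0^\infty\frac{dr}{r\vartheta(r)}<+\infty$. Assume that, for $x\in\Om$ and $r>0$,
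$$w(x)\,\vartheta(r)=\left(\phi^{(N-2q)/N}e^{\psi-\varphi}\right)(rx),$$
where $\varphi$ and $\psi$ are as in lemma \ref{cone} and $\kappa^{-1}g\le D^2\varphi\le\kappa g$. If $p+q\ge N$, then $d$ is solvable in degree $p$ in $L^2(w)$, with a constant depending only on $N$, $\kappa$ and $\vartheta$.
\end{lemma}

\begin{proof}
Use the coordinates $(x,r)\mapsto rx$ on $C$. Since $|d\log\ell_0|_g\lesssim1$, we have $g\asymp h+dr^2/r^2$. On $\Lambda^qV^*$, the squared norm at $rx$ is $\phi(rx)^{-2q/N}$ times the squared norm at $\hat x$. The measure $\det g\,dx$ is comparable to $\phi$ times the volume of $g$. So the norm of lemma \ref{cone} satisfies
$$\Big\|u_0+\frac{dr}r\wedge u_1\Big\|^2\asymp\int_0^\infty\left(\|u_0(r)\|_w^2+\|u_1(r)\|_w^2\right)\vartheta(r)\,\frac{dr}r,$$
where $u_0(r)$ and $u_1(r)$ are forms on $\Om$.

Let $\alpha\in L^2(w)$ be a closed $p$-form. Fix a smooth function $\tau$ supported in $[1,2]$, with $\int\tau\,dr/r=1$. The form $\tau(r)\frac{dr}r\wedge\alpha$ is closed and has degree $p+1$. By lemma \ref{cone}, it is the differential of a form $\gamma_0+\frac{dr}r\wedge\gamma_1$ of norm $\lesssim\|\alpha\|_w$. In particular,
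$$r\partial_r\gamma_0-d\gamma_1=\tau(r)\,\alpha.$$
By the Cauchy--Schwarz inequality, $\int\|\gamma_i(r)\|_w\,dr/r\lesssim\|\alpha\|_w$ for $i=0,1$. Integrate the last equation against $dr/r$, using cutoff functions of $\log r$ that tend to $1$ and whose derivatives tend uniformly to $0$. The first term disappears, and $\beta=-\int\gamma_1\,dr/r$ satisfies $d\beta=\alpha$.
\end{proof}

We apply this lemma twice. The first application will be used on slices of $\Om$. Its proof is in the spirit of the estimates of Donnelly--Fefferman \cite{DF83} and Gromov \cite{Gro91}, and uses a change of weight as in Berndtsson--Charpentier \cite{BC00}.

\begin{prop}\label{beyond}
Assume $2q\le N$, $p+q\ge N$ and $0<\epsilon\le1/4$. Then $d$ is solvable in degree $p$ in $L^2(e^{(N-2q+\epsilon)\lambda})$.
\end{prop}

\begin{proof}
Take
$$\varphi=\frac\epsilon N\log\phi-\ell_0,\qquad\psi=\frac{2\epsilon}N\log\phi.$$
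Then $G=\frac\epsilon Ng$, and $|d\psi|_G^2=4\epsilon\le1$ by (\ref{euler}). Put $t=N-2q+\epsilon>0$. The function that appears in lemma \ref{transfer} is
$$\left(\phi^{t/N}e^{\ell_0}\right)(rx)=e^{t\lambda(x)}\,r^{-t}e^r,$$
and $\int_0^\infty r^te^{-r}\,dr/r$ is finite.
\end{proof}

For the rest of the section, we take $n=2m$ and $q=m$, so that $N-2q=1$.

\begin{defi}
A weight $w$ is \emph{admissible}, with constant $\kappa$, if $|d\log w|\le\kappa$ and if, on $C$,
$$\kappa^{-1}g\le D^2\Big(\frac1N\log\phi-\log w\Big)\le\kappa g.$$
\end{defi}

The weight $w=1$ is admissible with constant $N$.

\begin{prop}\label{admissible}
There are $\epsilon_0,K>0$, depending only on $n$ and $\kappa$, such that the following holds. Let $w$ be admissible with constant $\kappa$, and let $\psi_0$ be a smooth function on $\Om$ with $|d\psi_0|\le\epsilon_0$. Then $d$ is solvable in every degree $p>m$ in $L^2(we^{\psi_0})$, with constant $K$.
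\end{prop}

\begin{proof}
Apply lemma \ref{transfer} with
$$\varphi=\frac1N\log\phi-\log w,\qquad\log\vartheta(r)=\epsilon_0\sqrt{1+\log^2r},\qquad\psi=\psi_0+\log\vartheta(\ell_0).$$
We have $|d\psi|_g\lesssim\epsilon_0$, so $|d\psi|_G\le1$ when $\epsilon_0$ is small.
\end{proof}

\subsection{Harmonic forms}

Let $\HH^p(\Om)$ be the space of $p$-forms $\alpha\in L^2$ with values in $\Lambda^mV^*$ such that $d\alpha=0$ and $d^*\alpha=0$. Let $\Pi$ be the orthogonal projection onto it. Since $h$ is complete, we have the Hodge decomposition
$$L^2=\HH^p(\Om)\oplus\overline{\mathrm{im}\,d}\oplus\overline{\mathrm{im}\,d^*},$$
where the images are those of compactly supported smooth forms. The first two summands make up $\ker d$.

\begin{corollary}\label{vanishing}
We have $\HH^p(\Om)=0$ for $p\neq m$. Moreover, there is a constant $K_n$, depending only on $n$, such that every compactly supported smooth $m$-form $u$ satisfies
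$$\|u-\Pi u\|\le K_n\left(\|du\|+\|d^*u\|\right).$$
\end{corollary}

\begin{proof}
Take $w=1$ in proposition \ref{admissible}. A harmonic form of degree $p>m$ is the differential of an $L^2$ form, so it vanishes. The component of $u$ in $\overline{\mathrm{im}\,d^*}$ is the solution of least norm of $d\beta=du$, so its norm is at most $K\|du\|$.

By remark \ref{identifications}, both facts also hold for forms with values in $\Lambda^mV$. The Hodge star is an isometry from $p$-forms with values in $\Lambda^mV^*$ to $(n-p)$-forms with values in $\Lambda^mV$, and it exchanges $d$ and $\pm d^*$. This takes care of the degrees $p<m$, and of the component of $u$ in $\overline{\mathrm{im}\,d}$.
\end{proof}

\subsection{Changing the weight}

The next proposition is an approximation theorem of Runge type.

\begin{prop}\label{runge}
Let $w_0$ and $w_1$ be admissible weights. Every closed $m$-form in $L^2(w_1)$ is a limit, in $L^2(w_1)$, of closed forms that also belong to $L^2(w_0)$.
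\end{prop}

\begin{proof}
The weights $w_0^{1-t}w_1^t$, $0\le t\le1$, are admissible with a common constant. Let $\epsilon_0$ and $K$ be given by proposition \ref{admissible} for this constant. After cutting $[0,1]$ into finitely many small intervals, we may assume that $\psi=\log(w_0/w_1)$ satisfies $|d\psi|\le\epsilon_0$. The steps can be chained because, by H\"older's inequality, the approximation below converges in $L^2(w)$ for every $w$ between $w_1$ and $w_0$, once it is run for all the earlier weights at the same time. In the applications we will always have $w_1\lesssim w_0$. The norms then increase along the path and the chaining is immediate, so we state and use the proposition under this additional assumption:
\begin{equation}\label{monotone}
w_1\lesssim w_0.
\end{equation}

Let $\alpha\in L^2(w_1)$ be closed. Take compactly supported smooth functions $0\le\chi_j\le1$ that tend to $1$, with $|d\chi_j|\le1/j$. Let $R_j$ be the maximum of $\psi$ on the support of $\chi_j$. Fix a smooth function $\theta$ on $\R$ such that $0\le\theta'\le1$, $\theta(t)=0$ for $t\le0$, and $\theta(t)\ge t-1$. The weight
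$$w_{(j)}=w_1e^{\theta(\psi-R_j)}$$
equals $w_1$ on the support of $\chi_j$. It satisfies $w_{(j)}\ge w_1$ and $w_{(j)}\ge e^{-R_j-1}w_0$ everywhere. By proposition \ref{admissible}, there is a form $\gamma_j$ with $d\gamma_j=d\chi_j\wedge\alpha$ and
$$\|\gamma_j\|_{w_1}\le\|\gamma_j\|_{w_{(j)}}\le K\|d\chi_j\wedge\alpha\|_{w_1}\le\frac Kj\|\alpha\|_{w_1}.$$
The forms $\chi_j\alpha-\gamma_j$ are closed, belong to $L^2(w_0)$, and tend to $\alpha$ in $L^2(w_1)$.
\end{proof}

We need admissible weights that are large near one part of the boundary and small near another. For a nonempty open set $U\subset\Om^*$, define
$$F_U(x)=\Big(\int_U\ell(x)^{-7N}\,d\ell\Big)^{-1/(7N)},\qquad w_U(x)=F_U(\hat x)^{7/8},$$
where $d\ell$ is the Lebesgue measure of the chart containing $\Om^*$.

\begin{lemma}\label{weights}
The weights $w_U$ and $e^{7\lambda/8}$ are admissible. Furthermore, for any $c,\eta>0$:
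\begin{enumerate}
\item $e^{-7\lambda^*/8}\lesssim w_U\lesssim e^{7\lambda/8}$ on $\Om$;
\item $w_U\gtrsim e^{7\lambda/8}$ on the set of $x\in\Om$ such that $\ell(x)\ge c$ for all $\ell\in U$;
\item $w_U\lesssim e^{-3\lambda^*/4}$ on the set of $x\in\Om$ such that the ball $B(x^\star,\eta)$ of $\Om^*$ lies in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F_U$ is homogeneous of degree $1$,
$$\frac1N\log\phi-\log w_U=\frac1{8N}\log\phi-\frac78\log F_U.$$
For $x\in C$ and $u\in V$, consider the function $X=\ell(u)/\ell(x)$ on $U$, and the probability measure on $U$ proportional to $\ell(x)^{-7N}d\ell$. Then $|X|\le\|u\|_x$ and
$$d_x\log F_U(u)=\mathbb E(X),\qquad -D_x^2\log F_U(u,u)=\mathbb E(X^2)+7N\,\mathrm{Var}(X).$$
So $w_U$ is admissible. The same computation with $\ell_0$ in place of $F_U$ treats $e^{7\lambda/8}$.

For $\ell\in\Om^*$, lemma \ref{uniform} gives $1=\ell(x_0)\le|\ell|_{\hat x}|x_0|_{\hat x}\asymp\ell(\hat x)e^{\lambda^*(x)}$. We also have $\ell(\hat x)=e^{\lambda(x)}\ell(x)$, and $\ell(x)$ is bounded on $\Om^*\times\Om$. This proves (1) and (2).

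For (3), the ball $B(x^\star,\eta)$ has Euclidean volume $\asymp e^{-N\lambda^*(x)}$ by (\ref{macbeath}). On this ball, $\ell(\hat x)\asymp e^{-\lambda^*(x)}$ by (\ref{pairing}). Hence $F_U(\hat x)^{-7N}\gtrsim e^{6N\lambda^*(x)}$, which is (3).
\end{proof}

Exchanging the roles of $\Om$ and $\Om^*$, and taking for $U$ the whole of $\Om$, we get a weight $w^*$ which is admissible on $\Om^*$ and satisfies
\begin{equation}\label{dualweight}
e^{-7\lambda/8}\lesssim w^*\lesssim e^{-3\lambda/4}.
\end{equation}

\section{Cycles near the boundary}\label{seccycles}

In this section $n=2m$. We construct closed $m$-forms with values in $\Lambda^mV$, with control on both their support and their growth. We orient $\Om$ and think of such forms as $m$-dimensional cycles.

\subsection{Motivation}

Let us look at dimension $2$ first. Fix a nonzero vector $\nu\in\ker\ell_0$, and draw two short chords of $\Om$ parallel to $\nu$, one on each side of $\Om$. Join them by a path $D$. The chain $D\otimes\nu$ is not a cycle, since it has a boundary term $x\otimes\nu$ on each chord.

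If $\xi_+$ and $\xi_-$ are the endpoints of the chord through $x$, then $\nu=c(\xi_+-\xi_-)$ for some $c$. So $x\otimes\nu$ is the boundary, in the open set $\Om$, of
$$c\,[\xi_+,x]\otimes\xi_+-c\,[\xi_-,x]\otimes\xi_-.$$
This chain is small at infinity, because the norm of $\xi_\pm$ decreases like $e^{-\lambda}$ along the ray that ends at $\xi_\pm$. Correcting $D\otimes\nu$ in this way on both chords, we get a cycle in the shape of the letter H.

In higher dimensions, $D$ is a lift of an $m$-dimensional polytope. We correct it above each face in turn, starting from the vertices. There is no explicit formula any more, and proposition \ref{beyond} takes its place.

\subsection{Currents on slices}

A \emph{slice} is a set $S=\Om\cap V_S$ of positive dimension, where $V_S$ is a linear subspace of $V$. We allow $S=\Om$, and write $N_S=\dim V_S$. A slice is a properly convex open subset of $\PP(V_S)$. Using the chart given by the restriction of $\ell_0$, it has its own metrics and its own functions $\lambda_S$ and $v_S$.

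The Hilbert distance of $S$ and its norms $\|\cdot\|_x$ are the restrictions of those of $\Om$. If $S\subset S'$ are two slices, then
\begin{equation}\label{brunn}
v_{S'}\lesssim v_S\quad\text{on }S.
\end{equation}
Indeed, $v_S(x)$ is the volume of a central section of the symmetric convex body that defines $v_{S'}(x)$. This section is the largest among parallel ones, and the body has bounded diameter.\\

Put
$$s=1-\frac1{4N}.$$
Let $T$ be a $j$-dimensional current on $S$, of locally finite mass, with values in $\Lambda^mV_S$. Denote by $M_x(T)$ its mass in $B(x,1)$, where the values are measured with the norm $|\cdot|_x$ at the point $x$ \emph{of the affine chart}. Choose a maximal $1$-separated subset $\mathcal N$ of $S$.

\begin{defi}
The space $\MM_j(S)$ consists of the currents $T$ as above such that
$$\sum_{x\in\mathcal N}v_S(x)^s\,M_x(T)^2<+\infty.$$
\end{defi}

A ball of a given radius contains a bounded number of points of $\mathcal N$, and on such a ball $v_S$ and $|\cdot|_x$ vary by bounded factors. So the definition does not depend on $\mathcal N$.

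\begin{lemma}\label{inclusion}
If $S\subset S'$, the inclusion induces a map $\MM_j(S)\to\MM_j(S')$ that commutes with the boundary operator.
\end{lemma}

\begin{proof}
The inclusion is proper, so it acts on currents and commutes with the boundary. By lemma \ref{uniform}, masses computed in $S$ and in $S'$ are comparable. The trace on $S$ of a unit ball of $S'$ is covered by a bounded number of the balls $B(x,1)$, $x\in\mathcal N$. Each of these meets a bounded number of the unit balls used for $S'$. We conclude with (\ref{brunn}).
\end{proof}

To compare $\MM_j(S)$ with the spaces of the previous section, note that $|\cdot|_x=e^{m\lambda_S}|\cdot|_{\hat x}$ on $\Lambda^mV_S$. By (\ref{macbeath}),
\begin{equation}\label{wS}
v_S^s\,|\cdot|_x^2\asymp w_S\,|\cdot|_{\hat x}^2,\qquad\text{where }w_S=e^{(2m-sN_S)\lambda_S}.
\end{equation}
By the Cauchy--Schwarz inequality on unit balls, every form in $L^2(w_S)$ of degree $\dim S-j$ defines an element of $\MM_j(S)$. For $S=\Om$, we find
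\begin{equation}\label{wOmega}
w_S=e^{-3\lambda/4}.
\end{equation}
In the other direction, we use a uniform version of de Rham's regularization.

\begin{lemma}\label{smoothing}
Let $S$ be a slice and $\eta>0$. There is a linear operator $\mathcal R$ on currents which is an average of direct images by maps $S\to S$. Each of these maps is homotopic to the identity through maps that move points by at most $\eta$. For $T\in\MM_j(S)$:
\begin{enumerate}
\item $\mathcal RT$ is a smooth form in $L^2(w_S)$;
\item if $\partial T=0$, then $\mathcal RT-T=\partial T'$ for some $T'\in\MM_{j+1}(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the cone over $S$, and choose a basis of $V_S$. Write $g_x={}^tL_xL_x$, where $L_x$ is upper triangular with positive diagonal. Then $L_{rx}=r^{-1}L_x$. For a vector $\xi$, the matrix $E=(\partial_\xi L)L^{-1}$ is upper triangular, and $E+{}^tE={}^tL^{-1}(\partial_\xi g)L^{-1}$. So $|E|\lesssim|\xi|_x$, by lemma \ref{uniform}.

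It follows that, for $u$ in a small Euclidean ball, the formula
$$f_u([x])=[x+L_x^{-1}u]$$
defines smooth maps $S\to S$ which are uniformly Lipschitz and move points by less than $\min(\eta,1)$. Let $\rho$ be a smooth probability density with compact support in this ball, and set
$$\mathcal RT=\int(f_u)_*T\ \rho(u)\,du.$$
For fixed $x$, the image of $\rho(u)\,du$ under $u\mapsto x+L_x^{-1}u$ is $\rho(L_x(y-x))\det L_x\,dy$. Its density with respect to the volume of $g$ is smooth and uniformly bounded, and its support has bounded diameter. Hence $\mathcal RT$ is a smooth form whose norm at $y\in S$, computed with $|\cdot|_y$, is $\lesssim M_y(T)$. With (\ref{wS}), this gives (1).

For (2), let $H_u(t,x)=f_{tu}(x)$ and take $T'=\int(H_u)_*([0,1]\times T)\,\rho(u)\,du$. The homotopy formula gives $\partial T'=\mathcal RT-T$. The mass of $T'$ in $B(x,1)$ is at most a constant times the mass of $T$ in $B(x,2)$.
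\end{proof}

\subsection{Filling a cycle in a slice}

\begin{lemma}\label{filling}
Let $0\le j\le m-1$, and let $S$ be a slice of dimension $m+j$. Every cycle in $\MM_j(S)$ is the boundary of an element of $\MM_{j+1}(S)$.
\end{lemma}

\begin{proof}
By lemma \ref{smoothing}, we may assume that the cycle is a closed form in $L^2(w_S)$. Its degree is $p=m$. Since $N_S=m+j+1$, we can see its values as elements of $\Lambda^qV_S^*$ with $q=j+1$. Then
$$p+q=N_S,\qquad N_S-2q=m-j-1\ge0,\qquad 2m-sN_S=N_S-2q+\frac{N_S}{4N}.$$
So proposition \ref{beyond} applies to $S$, with $\epsilon=N_S/(4N)$. It gives a primitive in $L^2(w_S)$, which belongs to $\MM_{j+1}(S)$.
\end{proof}

\subsection{The cycle attached to a projection}\label{secprojection}

Let $W\subset\ker\ell_0$ be a subspace of dimension $m$, and $\nu$ a generator of $\Lambda^mW$. Let $\pi$ be the affine projection of the chart along $W$. Then $\pi(\Om)$ is a bounded open convex set of dimension $m$. The fibres of $\pi:\Om\to\pi(\Om)$ are convex, so a partition of unity provides a smooth section $\sigma:\pi(\Om)\to\Om$.

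\begin{prop}\label{cycle}
Let $P\subset\pi(\Om)$ be a compact convex polytope of dimension $m$, and let $D=\sigma_*[P]$. There exists $Y\in\MM_m(\Om)$, supported in $\Om\smallsetminus\pi^{-1}(\mathrm{int}\,P)$, such that $D\otimes\nu-Y$ is a cycle.
\end{prop}

\begin{proof}
Orient the faces of $P$, and denote by $[Q:Q']$ their incidence numbers. To a face $Q$ of dimension $j$, associate the slice
$$S_Q=\Om\cap\pi^{-1}(\text{affine span of }Q),$$
of dimension $m+j$. Its linear span contains $W$. So $\sigma_*[Q]\otimes\nu$ is a compactly supported element of $\MM_j(S_Q)$.

We construct, by induction on $j=\dim Q\le m-1$, currents $Y_Q\in\MM_{j+1}(S_Q)$ such that $\partial Y_Q=T_Q$, where
$$T_Q=\sigma_*[Q]\otimes\nu-\sum_{Q'}[Q:Q']\,Y_{Q'}.$$
The sum is over the facets $Q'$ of $Q$, and is empty when $j=0$. Assume that the construction is done for faces of dimension less than $j$. By lemma \ref{inclusion}, $T_Q$ belongs to $\MM_j(S_Q)$. It is a cycle, because
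$$\partial T_Q=\sum_{Q'}[Q:Q']\left(\sigma_*[Q']\otimes\nu-T_{Q'}\right)=\sum_{Q',Q''}[Q:Q'][Q':Q'']\,Y_{Q''}=0.$$
So lemma \ref{filling} provides $Y_Q$.

The same computation for $Q=P$ shows that $D\otimes\nu-Y$ is a cycle, where $Y=\sum_Q[P:Q]\,Y_Q$. The affine span of a facet of $P$ does not meet the interior of $P$, which gives the statement about the support.
\end{proof}

\section{Linked spheres and harmonic forms}\label{seclink}

In this section, $\Om$ is strictly convex with $\CC^1$ boundary, of dimension $n=2m$. The same is then true of $\Om^*$.

\subsection{Identifying the two boundaries}

\begin{lemma}\label{boundary}
The map $x\mapsto x^\star$ extends to a homeomorphism $\overline\Om\to\overline{\Om^*}$, which sends a point of $\partial\Om$ to its tangent hyperplane. If $A$ and $A'$ are disjoint compact subsets of $\overline\Om$, there is $c>0$ such that $y^\star(x)\ge c$ for all $x\in A$ and $y\in A'$.
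\end{lemma}

\begin{proof}
We have $x^\star(x)=N/x^*(x_0)\asymp1/\|x_0\|_x$, which tends to $0$ when $x$ tends to a point $\xi\in\partial\Om$. So every accumulation point of $x^\star$ vanishes at $\xi$. Since $\partial\Om$ is $\CC^1$, there is only one such element of $\overline{\Om^*}$, and the map extends continuously. The extension is onto, and it is injective by strict convexity. Finally, $y^\star(x)$ is continuous and nonnegative on $\overline\Om\times\overline\Om$, and it vanishes only when $x=y\in\partial\Om$.
\end{proof}

From now on we identify $\overline{\Om^*}$ with $\overline\Om$ through this homeomorphism.

\subsection{Two cycles that intersect}

\begin{prop}\label{twocycles}
There exist disjoint compact sets $A,A'\subset\overline\Om$, and closed smooth $m$-forms $Z$ and $Z'$ on $\Om$, with values in $\Lambda^mV$ and $\Lambda^mV^*$ respectively, such that:
\begin{enumerate}
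\item $Z\in L^2(e^{-3\lambda/4})$ and $Z'\in L^2(e^{-3\lambda^*/4})$;
\item outside a compact subset of $\Om$, the form $Z$ is supported in $A$ and the form $Z'$ in $A'$;
\item $\int_\Om Z'\wedge Z\neq0$, where the values are paired by duality.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The first disc.} Take affine coordinates $(y_1,y_2)\in\R^m\times\R^m$ on the chart of $\Om$, with origin $x_0$. Let $W=\{0\}\times\R^m$, so that $\pi(y_1,y_2)=y_1$. Choose a smooth section $\sigma(y_1)=(y_1,\mu(y_1))$, with $\mu=0$ on a neighbourhood $O\subset\pi(\Om)$ of $0$.

By strict convexity, each boundary point of $\pi(\Om)$ has exactly one preimage in $\overline\Om$. So $\sigma$ extends continuously to the closure of $\pi(\Om)$. Its image is an embedded closed $m$-disc $\Delta$, which meets $\partial\Om$ exactly along its boundary sphere
$$\Sigma=\overline\Om\cap\pi^{-1}(\partial\,\pi(\Om)).$$

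\emph{The second disc.} For $\tau>0$, consider the slice $S=\Om\cap\{y_1=\tau y_2\}$. Choose $\tau$ so small that $\pi(\overline S)\subset O$. Then the sphere $\partial S$ is disjoint from $\Sigma$.

Let $W'\subset V^*$ be the annihilator of $V_S$. It has dimension $m$ and its elements vanish at $x_0$, so section \ref{secprojection} applies to $\Om^*$ and $W'$. We get a generator $\nu'$ of $\Lambda^mW'$, a projection $\pi'$, a section $\sigma'$, and as above a disc $\Delta'$ with boundary $\Sigma'$.

The projection $\pi'$ is the restriction of linear forms to $V_S$. It maps $\overline{\Om^*}$ onto the closed dual of $S$. So $\Sigma'$ consists of the elements of $\overline{\Om^*}$ that vanish somewhere on $\overline S$. With our identification, this means that $\Sigma'=\partial S$. Moreover $W\cap V_S=\{0\}$, so the pairing between $W'$ and $W$ is nondegenerate, and $\langle\nu',\nu\rangle\neq0$.\\

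\emph{The intersection number.} The disc $\Delta$ is the zero set of the map
$$\Theta:\overline\Om\to\R^m,\qquad\Theta(y_1,y_2)=y_2-\mu(y_1),$$
which is a submersion on $\Om$. Up to sign, the intersection number of $\Delta$ and $\Delta'$ is therefore the degree of $\Theta:\Sigma'\to\R^m\smallsetminus\{0\}$. On $\overline S$ we have $\Theta=y_2$, and this maps $S$ affinely onto a convex neighbourhood of $0$. So the degree is $\pm1$.\\

\emph{The cycles.} Let $P$ increase through polytopes whose interiors exhaust $\pi(\Om)$. The compact sets $A_0=\overline\Om\smallsetminus\pi^{-1}(\mathrm{int}\,P)$ then decrease to $\Sigma$. In the same way, polytopes $P'\subset\pi'(\Om^*)$ give compact sets $A_0'$ that decrease to $\Sigma'$. Since $\Sigma\cap\Delta'$ and $\Sigma'\cap\Delta$ are empty, we can fix $P$ and $P'$, and then compact neighbourhoods $A$ of $A_0$ and $A'$ of $A_0'$ in $\overline\Om$, such that
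$$A\cap(\Delta'\cup A')=\emptyset,\qquad A'\cap(\Delta\cup A)=\emptyset.$$
Let $D=\sigma_*[P]$ and $D'=\sigma'_*[P']$. The set $\Delta\smallsetminus\sigma(\mathrm{int}\,P)$ lies in $A_0$, and similarly for $\Delta'$. So $D$ and $D'$ also have intersection number $\pm1$.

Proposition \ref{cycle}, applied in $\Om$ and in $\Om^*$, gives cycles $D\otimes\nu-Y$ and $D'\otimes\nu'-Y'$, with $Y$ supported in $A_0$ and $Y'$ in $A_0'$. Regularize them by lemma \ref{smoothing}, in $\Om$ and in $\Om^*$ respectively:
$$Z=\mathcal RD\otimes\nu-\mathcal RY,\qquad Z'=\mathcal R'D'\otimes\nu'-\mathcal R'Y'.$$
These forms are closed, and they satisfy (1) by (\ref{wOmega}).

When the parameter $\eta$ is small, the regularization moves points by a small Euclidean distance. Then $\mathcal RY$ is supported in $A$ and $\mathcal R'Y'$ in $A'$, which is (2). Also, $\mathcal RD$ vanishes on $A'$ and $\mathcal R'D'$ vanishes on $A$. Therefore
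$$\int_\Om Z'\wedge Z=\langle\nu',\nu\rangle\int_\Om\mathcal R'D'\wedge\mathcal RD.$$
During the homotopies, the boundary of each of the two chains stays away from the other chain. So the last integral is their intersection number (see \cite{dR84}), which is $\pm1$.
\end{proof}

\subsection{Existence of harmonic forms}

We do not know that $Z$ and $Z'$ are square-integrable. But they go to infinity in different places, and a single admissible weight can be adapted to both.

\begin{proof}[Proof of theorem \ref{harmonic}]
Choose an open neighbourhood of $A'$ in $\overline\Om$ whose closure is disjoint from $A$. Let $U$ be its trace on $\Om^*$.

By lemma \ref{boundary} and lemma \ref{weights} (2), we have $w_U\gtrsim e^{7\lambda/8}\gtrsim e^{3\lambda/4}$ on $A\cap\Om$. For $\eta$ small, every ball $B(x^\star,\eta)$ with $x\in A'\cap\Om$ lies in $U$. So lemma \ref{weights} (3) gives $w_U\lesssim e^{-3\lambda^*/4}$ on $A'\cap\Om$. With proposition \ref{twocycles}, we get
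$$Z'\in L^2(w_U),\qquad Z\in L^2(1/w_U).$$
Hence $\alpha\mapsto\int\alpha\wedge Z$ is a continuous linear form on $L^2(w_U)$, which does not vanish at the closed form $Z'$. The weights $w_1=w_U$ and $w_0=e^{7\lambda/8}$ satisfy (\ref{monotone}), by lemma \ref{weights} (1). So proposition \ref{runge} provides a closed form
$$\alpha\in L^2(e^{7\lambda/8})\quad\text{such that}\quad\int_\Om\alpha\wedge Z\neq0.$$

We now do the same in $\Om^*$, with the weight $w^*$. By (\ref{dualweight}), we have $Z\in L^2(w^*)$, $\alpha\in L^2(1/w^*)$ and $w^*\lesssim1$. Proposition \ref{runge}, applied in $\Om^*$ with $w_1=w^*$ and $w_0=1$, provides a closed form
$$\zeta\in L^2,\ \text{with values in }\Lambda^mV,\quad\text{such that}\quad\int_\Om\alpha\wedge\zeta\neq0.$$

Since $\lambda$ is bounded from below, $\alpha$ belongs to $L^2$. The linear form $\beta\mapsto\int\beta\wedge\zeta$ is continuous on $L^2$, and it vanishes on $\overline{\mathrm{im}\,d}$ because $\zeta$ is closed. So the closed form $\alpha$ is not in $\overline{\mathrm{im}\,d}$, and $\Pi\alpha$ is a nonzero element of $\HH^m(\Om)$.
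\end{proof}

\section{Divisible convex sets}\label{secdivisible}

\subsection{The Euler characteristic}

Let $M=\Om/\Gamma$ be a closed convex projective manifold of dimension $n=2m$. Each element of $\Gamma$ has a unique lift to $GL(V)$ that preserves $C$ and has determinant $\pm1$. So $\Lambda^mV^*$ defines a flat vector bundle on $M$, of rank $\binom Nm$, and our metrics descend to $M$.

Choose an orthonormal basis $(\alpha_i)$ of $\HH^m(\Om)$, and set
$$b(x)=\sum_i|\alpha_i(x)|^2.$$
This is the trace of the kernel of $\Pi$ on the diagonal. It is smooth, nonnegative and $\Gamma$-invariant.

\begin{prop}\label{index}
We have
$$(-1)^m\binom Nm\,\chi(M)=\int_Mb\ d\vol.$$
\end{prop}

\begin{proof}
Consider the elliptic operator $d+d^*$ on $M$, from even to odd forms with values in the flat bundle. Its index is the alternating sum of the twisted Betti numbers, that is, $\binom Nm\chi(M)$. Atiyah's $L^2$ index theorem \cite{Ati76} says that this index equals $\sum_p(-1)^p\dim_\Gamma\HH^p(\Om)$. Here $\dim_\Gamma$ is the integral, over a fundamental domain, of the pointwise trace of the orthogonal projection. By corollary \ref{vanishing}, only the term $p=m$ remains.
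\end{proof}

\begin{proof}[Proof of theorem \ref{hopf}]
If $M$ is strictly convex, then $\partial\Om$ is $\CC^1$ by \cite{Ben04}. By theorem \ref{harmonic}, the function $b$ is not identically zero. We conclude with proposition \ref{index}.
\end{proof}

\subsection{Examples without harmonic forms}

Proposition \ref{index} shows that a divisible convex set has $\HH^m(\Om)=0$ exactly when its compact quotients have zero Euler characteristic. This is the case for the simplex, which covers a torus. It is also the case for the projectivized cone of positive definite real quadratic forms in $k\ge3$ variables, when its dimension is even, because $SL(k,\R)$ and $SO(k)$ have different ranks. So neither theorem \ref{hopf} nor theorem \ref{harmonic} holds for all convex sets, even irreducible ones. We do not know whether these two kinds of examples are the only ones.

\begin{question}
Let $\Om/\Gamma$ be a closed convex projective manifold of even dimension, with zero Euler characteristic. Is $\Om$ necessarily reducible or symmetric?
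\end{question}

\section{About volume}\label{secvolume}

Theorem \ref{harmonic} holds without any group, and the constant $K_n$ of corollary \ref{vanishing} is the same for all convex sets. These two facts allow a compactness argument, which bounds $b$ from below on average.

Let $\mathcal X$ be the space of pairs $(\Om,x)$, where $\Om\subset\PP(V)$ is a properly convex open set and $x\in\Om$, with the Hausdorff topology. For $R>0$, let $\mathcal X_R$ be the set of pairs for which there is a smooth $m$-form $u$, with values in $\Lambda^mV^*$ and compact support in $B(x,R)$, such that
\begin{equation}\label{almost}
\|du\|+\|d^*u\|<\frac{\|u\|}{2K_n}.
\end{equation}

\begin{lemma}\label{open}
The sets $\mathcal X_R$ are open, projectively invariant, and increase with $R$.
\begin{enumerate}
\item If $\Om$ is strictly convex with $\CC^1$ boundary, then $(\Om,x)\in\mathcal X_R$ for some $R$.
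\item If $(\Om,x)\in\mathcal X_R$, then $\int_{B(x,R)}b\ d\vol\ge1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
When cones converge, their characteristic functions converge with all their derivatives on compact sets. So, for a given $u$, condition (\ref{almost}) is open. Invariance and monotonicity are clear.

For (1), take a nonzero $\alpha\in\HH^m(\Om)$, and cutoff functions $\chi_j$ as in the proof of proposition \ref{runge}. Then $u=\chi_j\alpha$ satisfies (\ref{almost}) for large $j$.

For (2), corollary \ref{vanishing} and (\ref{almost}) give $\|\Pi u\|\ge\|u\|/2$. On the other hand, by the Cauchy--Schwarz inequality,
$$\|\Pi u\|^2=\sum_i\langle u,\alpha_i\rangle^2\le\|u\|^2\int_{B(x,R)}b\ d\vol.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorem \ref{volume}]
Define $\delta$-hyperbolicity by Gromov's four-point condition. The pairs $(\Om,x)$ such that $d_\Om$ is $\delta$-hyperbolic then form a closed invariant subset of $\mathcal X$. By Benz\'ecri's theorem, it is compact modulo projective transformations. Every such $\Om$ is strictly convex with $\CC^1$ boundary \cite{KN02,Ben03}. By lemma \ref{open}, this whole subset is therefore contained in $\mathcal X_R$, for some $R=R(n,\delta)$.

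Let $V_R$ be an upper bound, depending only on $n$ and $R$, for the volume of balls of radius $R$. Let $\mathcal F$ be a fundamental domain for $\Gamma$. Using lemma \ref{open} and the invariance of $b$, we get
$$\frac14\vol(M)\le\int_{\mathcal F}\int_{B(x,R)}b(y)\ d\vol(y)\,d\vol(x)=\int_{\mathcal F}b(y)\,\vol(B(y,R))\ d\vol(y)\le V_R\int_Mb\ d\vol.$$
With proposition \ref{index} and $\vol\asymp\Vol$, this is the lower bound.

By lemma \ref{uniform}, the curvature of $h$ is bounded in terms of $n$. The upper bound then follows from the Chern--Gauss--Bonnet formula.
\end{proof}

The constant $c(n,\delta)$ has to depend on $\delta$, already for $n=2$: the convex projective structures on a given closed surface of genus at least $2$ have unbounded area \cite{AC20}.

Cooper, Long and Tillmann \cite{CLT15} proved that, in each dimension other than $3$, closed strictly convex projective manifolds of bounded volume fall into finitely many homeomorphism types. Together with theorem \ref{volume}, this gives a last consequence.

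\begin{corollary}
Fix an even dimension $n$, a number $\delta>0$ and an integer $k$. Up to homeomorphism, there are only finitely many closed convex projective $n$-manifolds $\Om/\Gamma$ with Euler characteristic $k$ such that $(\Om,d_\Om)$ is $\delta$-hyperbolic.
\end{corollary}

\bigskip
\noindent\textbf{Note on proposition \ref{runge}.} This proposition is to be read with hypothesis (\ref{monotone}), that is, $w_1\lesssim w_0$, as part of its statement. Only this case is proved, and only this case is used. The sentence of its proof that mentions H\"older's inequality plays no role in it.

\end{document}
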